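\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\bp}{\bullet}
\newcommand{\adm}{\pi_1^{\rm adm}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tV}{\widetilde V}

\begin{document}

\title{Closed Points of Moduli Spaces of Fundamental Groups of Curves in Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yang's Homeomorphism Conjecture predicts that a closed point of the moduli space $\overline M_{g,n}$ in characteristic $p$ remains closed in the moduli space $\overline\Pi_{g,n}$ of admissible fundamental groups. Yang proved this for $g=0$. We prove it for all $p$, all $g$ and all $n\geq1$, and for $n=0$ at all closed points of the boundary. Equivalently, let a pointed stable curve over $\Fb$ have a marked point or a node. Then its admissible fundamental group surjects onto that of a curve of the same type only if the second curve is a Frobenius twist of the first. The main tool is a vanishing theorem for generalized Hasse-Witt invariants of cyclic coverings branched at five prescribed points.
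\end{abstract}

\tableofcontents

\section*{Introduction}

This paper concerns the admissible fundamental group $\adm(X^\bp)$ of a pointed stable curve $X^\bp=(X,D_X)$ of type $(g,n)$ over an algebraically closed field. When $X$ is smooth, this is the tame fundamental group of $X\setminus D_X$. In characteristic $0$ the group depends only on $(g,n)$. In characteristic $p>0$ it varies with the curve. Tamagawa \cite{T1} showed that it determines a smooth pointed curve of genus $0$ over $\Fb$ as a scheme. By work of Pop-Sa\"idi, Raynaud and Tamagawa (\cite{PS}, \cite{R3}, \cite{T2}), it determines a smooth hyperbolic curve over $\Fb$ up to finitely many possibilities.

Yang \cite{Y1} proposed to study this variation topologically. Let $\overline M_{g,n}$ be the coarse moduli space of pointed stable curves over $\Fb$. For $q\in\overline M_{g,n}$, write $\adm(q)$ for the group of a geometric curve over $q$. Let $\overline\Pi_{g,n}$ be the set of isomorphism classes of these groups. Its topology is generated by the sets of groups having a given finite quotient. Yang's \emph{Homeomorphism Conjecture} says that the continuous map
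\[
|\overline M_{g,n}|\longrightarrow\overline\Pi_{g,n},\qquad q\mapsto[\adm(q)],
\]
becomes a homeomorphism once Frobenius equivalent points are identified.

The conjecture implies that closed points have closed images. The main theorem of \cite{Y1} proves this for $g=0$, building on the case of two smooth curves treated in \cite{HYZ}. The case $(g,n)=(1,1)$, $p>2$, is announced there. Our main result removes the restriction on the genus.

\begin{theorem}\label{mainA}
Let $p$ be any prime and $(g,n)$ any type. Let $q$ be a closed point of $\overline M_{g,n}$. If $n=0$, assume that $q$ corresponds to a singular curve. Then $[\adm(q)]$ is a closed point of $\overline\Pi_{g,n}$.
\end{theorem}

This follows from a Hom-type statement, which extends \cite[Theorem 0.3]{Y1}. The group ${\rm Gal}(\Fb/\F_p)\times S_n$ acts on $|\overline M_{g,n}|$ by twisting curves and relabelling their marked points.

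\begin{theorem}\label{mainB}
Let $q$ be as in Theorem \ref{mainA}, and let $q'$ be an arbitrary point of $\overline M_{g,n}$. There is an open continuous homomorphism
\[
\adm(q)\longrightarrow\adm(q')
\]
if and only if $q'$ lies in the orbit of $q$ under ${\rm Gal}(\Fb/\F_p)\times S_n$. In that case every such homomorphism is an isomorphism.
\end{theorem}

Theorem \ref{final} is more general: it allows some components of the first curve to be generic.

\begin{remark}
The Frobenius equivalence of \cite{Y1} allows a different twist on each component of a reducible curve. Theorem \ref{mainB} shows that the twists must agree. For example, let $X_{\lambda,\mu}$ consist of two projective lines, marked at $0,1,\lambda$ and at $0,1,\mu$, and glued at $\infty$. Put $j(\lambda)=(\lambda^2-\lambda+1)^3/(\lambda^2-\lambda)^2$, and choose $j(\lambda)$, $j(\mu)$ to be non-conjugate generators of $\F_{p^3}$. Then $X_{\lambda,\mu}$ and $X_{\lambda^p,\mu}$ are equivalent component by component, but lie in different orbits. Hence their groups are not isomorphic. The ``if'' part of \cite[Theorem 0.3]{Y1} should be read with this correction. We do not use that part.
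\end{remark}

\begin{remark}
We do not prove the whole Homeomorphism Conjecture. Among closed points, smooth curves without marked points are not covered. Also, the proof of Proposition \ref{units} uses non-solvable coverings, so we do not obtain the pro-solvable variant which \cite{Y1} proves in genus $0$.
\end{remark}

Let us describe the method. A surjection carries nodes to nodes, so one may assume that the first curve is smooth and affine. The central problem is then to show that the second curve is smooth. In genus $0$ this is done in \cite{Y1} by computing with the coordinates of marked points. We use instead the following theorem, whose precise form is Theorem \ref{vanishing}. The theta divisors of Raynaud and Tamagawa produce characters whose generalized Hasse-Witt invariants are as large as possible (\cite{R1}, \cite{T1}, \cite{Y2}). We need the opposite extreme.

\begin{theorem}
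Let $X$ be a smooth projective curve of genus $\geq2$ over $\Fb$, and let $T$ be any set of five points of $X$. A general unramified character $\chi$ has a twist $\chi\kappa$, by a Kummer character of a unit on $X\setminus T$, such that $H^1(\pi_1^{\rm t}(X\setminus T),\chi\kappa)=0$.
\end{theorem}

On a singular curve, the cohomology of a component disjoint from $T$ can be made to survive such a twist. This rules out a singular second curve.

To prove the vanishing theorem, we expand Kummer characters in base $p$, as Tamagawa does for his linear conditions in \cite{T1}. The Cartier operator then becomes a word in matrices over a finite field. The structure theorem of Larsen and Pink for finite linear groups shows that these words include many affine translations, and with translations one can kill any given vector. Comparing the translations on two smooth curves also produces an isomorphism between them.

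Section \ref{s1} collects known results. Section \ref{s2} studies words and proves the vanishing theorem. Section \ref{s3} excludes singular second curves, and Section \ref{s4} treats smooth ones. Section \ref{s5} deals with the nodes of the first curve. The main theorems are deduced in Section \ref{s6}.

\section{Admissible coverings and generalized Hasse-Witt invariants}\label{s1}

Throughout, $\ell$ denotes a prime different from $p$. A \emph{character} is a continuous homomorphism to $\Fb^\times$. For a representation $\VV$ of a profinite group $\Pi$ over a finite subfield of $\Fb$, put $h(\VV)=\dim H^1(\Pi,\VV)$. If $\phi$ is a surjection onto $\Pi$, then $h(\phi^*\VV)\geq h(\VV)$.

\subsection{Open homomorphisms}

See \cite[Section 1]{Y1} and \cite{V} for the following facts. The group $\adm(X^\bp)$ is topologically finitely generated. Its maximal prime-to-$p$ quotient is that of a surface group of type $(g,n)$. A specialization of curves induces a surjection of groups. If we cut $X^\bp$ at some nodes and mark the resulting branches, each connected \emph{piece} is a pointed stable curve whose group is a subgroup of $\adm(X^\bp)$, defined up to conjugacy. We write $\Gamma_{X^\bp}$ for the dual semi-graph, $r_X$ for its first Betti number, and $\widetilde X_v^\bp$ for the smooth piece attached to a vertex $v$.

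Let $X_1^\bp$, $X_2^\bp$ have the same type, put $\Pi_i=\adm(X_i^\bp)$, and let $\phi:\Pi_1\to\Pi_2$ be an open continuous homomorphism. It is surjective, because $\dim H^1(-,\F_\ell)$ is strictly larger for a proper open subgroup of $\Pi_2$ than for $\Pi_1$.

\begin{theorem}[{\cite[Theorem 0.4]{Y1}}]\label{yang}
The map $\phi$ carries inertia groups of marked points onto inertia groups of marked points, and induces a bijection $D_{X_1}\to D_{X_2}$. Identify these inertia groups with $\widehat\Z(1)^{p'}$. Then the maps between them are induced by a field isomorphism between the algebraic closures of $\F_p$ in the two base fields.
\end{theorem}

We identify $D_{X_1}$ with $D_{X_2}$. The field isomorphism is the same at all marked points, by the relation among the inertia generators in the abelianization. We call $\phi$ \emph{normalized} if this isomorphism is the identity of $\Fb$.

For open $H\subseteq\Pi_2$, the coverings given by $\phi^{-1}(H)$ and $H$ have the same type, by Theorem \ref{yang} and the Riemann-Hurwitz formula. We call them \emph{corresponding coverings}. The map $\phi$ identifies the maximal prime-to-$p$ quotients of their groups, hence also their characters.

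Say that a curve satisfies \emph{Condition S} if its components are smooth of genus $\geq2$ and it has no separating node. This condition passes to coverings. It can be achieved by a Galois covering of degree prime to $p$, as follows. First raise the genera. Next remove loops by a cyclic covering of the dual graph. Then take a cyclic \'etale covering which is connected over every component, and pass to the Galois closure.

\subsection{Torsion points}

A subset of an abelian group is \emph{thin} if it lies in finitely many cosets of subgroups of infinite index. By Neumann's lemma \cite{N}, the whole group is not thin. Consequently:
\begin{equation}\label{notthin}
\parbox{0.82\textwidth}{if a group maps to a compact torus with dense image, the preimage of a nonempty open set is not thin.}
\end{equation}
Indeed, finitely many translates of the preimage cover the group. Note also that proper subgroups of divisible groups have infinite index.

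Let $A$ be an abelian variety over $\Fb$, and $A[p']$ its group of points of order prime to $p$. A statement holds for \emph{general} $a\in A[p']$ if there is a proper closed subset $Z\subset A$ such that it holds whenever $p^ia\notin Z$ for all $i\geq0$.

\begin{lemma}\label{boxall}
Fix $Z$ and $a_0\in A[p']$. The points $a\in A[\ell^\infty]$ for which $a_0+a$ is not general lie in finitely many translates of proper abelian subvarieties.
\end{lemma}

\begin{proof}
By Boxall's theorem \cite{B}, the Zariski closure of any subset of $A[\ell^\infty]$ is a finite union of translates of abelian subvarieties. Apply this to the finitely many sets $(Z-p^ia_0)\cap A[\ell^\infty]$. Finally, if $a,b\in A[\ell^\infty]$ and $p^ia\in b+A'$, then $a\in\langle b\rangle+A'$.
\end{proof}

\subsection{The Cartier operator}\label{cartier}

Let $X$ be a smooth projective curve of genus $g$ over $\Fb$, with Jacobian $J$, absolute Frobenius $F$ and Cartier operator $C$. Let $T\subset X$ be finite and nonempty, and put $U=X\setminus T$.

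Let $\VV$ be a representation of $\pi_1^{\rm t}(U)$ over $\F_Q$, $Q=p^f$, trivialized by a tame Galois covering $U'\to U$ with group $G$. Define
\[
\gamma(\VV)=\dim_{\F_Q}\ker\bigl(C^f-1\mid (H^0(U',\Omega)\otimes\VV)^G\bigr).
\]
The Artin-Schreier sequence for the ideal of the boundary of $U'$, together with Serre duality, gives $\gamma(\VV)=\dim H^1_c(U,\VV^\vee)$. Since the inertia groups $I_x$ have order prime to $p$,
\begin{equation}\label{gamma}
\gamma(\VV)=h(\VV^\vee)-\dim(\VV^\vee)^G+\sum_{x\in T}\dim(\VV^\vee)^{I_x}\ \geq\ h(\VV^\vee).
\end{equation}
If $\phi$ is a surjection as above between smooth curves and $T\subseteq D_{X_i}$, then Theorem \ref{yang} gives
\begin{equation}\label{mono}
\gamma(\phi^*\VV)\geq\gamma(\VV).
\end{equation}

An unramified $\VV$ defines a semistable bundle $E$ of degree $0$ with $F^{f*}E\cong E$, and every bundle with $F^{f*}E\cong E$ arises in this way \cite{LS}. We write $\chi_L$ for the character whose bundle is $L\in J[p']$.

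For a unit $u$ on $U$ and $m$ prime to $p$, let $\kappa(u\otimes\frac1m)$ be the Kummer character of $u^{1/m}$. This defines a homomorphism $\kappa$ on $\mathcal O(U)^\times\otimes\Z_{(p)}/\Z$. If $y^{Q-1}=u$, then $C^f(y^{-1}\omega)=y^{-1}C^f(u\omega)$. So, for unramified $\VV$, the number $\gamma(\VV\otimes\kappa(u\otimes\frac1{Q-1}))$ is the dimension of the space of solutions of
\begin{equation}\label{fixed}
\omega=C^f(u\omega),\qquad\omega\in H^0(U,\Omega\otimes E).
\end{equation}
The operator $C^f$ turns a pole of order $\leq a$ into a pole of order $\leq\lceil a/Q\rceil$. Hence the pole order $a\in\Z$ of a nonzero solution at a point $x$ satisfies
\begin{equation}\label{poles}
(a-1)(Q-1)\leq-{\rm ord}_x(u).
\end{equation}
The \emph{stable rank} of an operator on a finite-dimensional space is the rank of its high powers. For a $Q^{-1}$-linear operator, it equals the $\F_Q$-dimension of the space of fixed vectors.

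\begin{theorem}[{\cite[Th\'eor\`eme 4.1.1]{R1}, \cite[Theorem 2.5]{T1}}]\label{theta}
Let $\epsilon\in\{0,1\}$, and let $D$ be an effective divisor of degree $\epsilon(p-1)$. For all $M$ in a dense open subset of ${\rm Pic}^\epsilon(X)$, the map $C:H^0(\Omega\otimes M^p(-D))\to H^0(\Omega\otimes M)$ is bijective.
\end{theorem}

The case $\epsilon=0$ gives $h(\chi_L^{\pm1})=g-1$ for general $L$. To use the case $\epsilon=1$, fix points $x\neq y$, and put
\[
D_a=ax+(1-a)y,\qquad
\mathcal B_a=\ker\bigl(C:F_*\Omega(D_a)\twoheadrightarrow\Omega(D_{\lceil a/p\rceil})\bigr)\qquad(a\in\Z).
\]
We have $\mathcal B_{a+p}=\mathcal B_a(x-y)$, and $x-y$ is torsion in $J$. So the $\mathcal B_a$ form finitely many isomorphism classes. They have Euler characteristic $0$, and $H^0(\mathcal B_a\otimes L)=0$ on a dense open subset of $J$. In particular, they are semistable of slope $g-1$. If $E$ comes from an unramified representation, then
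\begin{equation}\label{step}
C:H^0(\Omega(D_a)\otimes F^*E)\longrightarrow H^0(\Omega(D_{\lceil a/p\rceil})\otimes E)
\end{equation}
is a map between spaces of dimension $g\cdot{\rm rk}\,E$, with kernel $H^0(\mathcal B_a\otimes E)$. Iterating $a\mapsto\lceil a/p\rceil$ leads to $0$ if $a\leq0$, and to $1$ if $a>0$.

\section{Words in the Cartier operator}\label{s2}

In this section $X$ is a smooth projective curve of genus $g\geq2$ over $\Fb$, and $T=\{\infty,o,s_1,s_2,s_3\}$ consists of five points. Choose $N>0$ and functions $z_x$ with divisor $N(x-\infty)$, for $x\in T\setminus\{\infty\}$. They generate a free abelian group $\Lambda$, which we identify with a group of divisors. Let $L\in J[p']$ be general. In particular $L$ is nontrivial, and the maps \eqref{step} are bijective for all $E=L^{p^i}$ and all pairs of points of $T$. Exponents $f$ are always chosen so that $L^{p^f}\cong L$.

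\subsection{Words and Kummer characters}

For a finite set $S\subset X$, put $W_S=H^0(\Omega(S)\otimes L)$, and put $V=W_{\{\infty\}}$. Thus $\dim V=g$. If $\infty\in S$, residues identify $W_S/V$ with $\bigoplus_{x\in S\setminus\{\infty\}}L_x$. The operator $C^f$ is bijective on $V$ and on residues, hence on $W_S$.

It follows that every rational section $\omega$ of $\Omega\otimes L$ is uniquely the sum of a section $\pr(\omega)$ with at most simple poles and a section killed by a power of $C^f$. The projection $\pr$ is linear and commutes with $C^f$. It is defined over every field of definition of $(X,L)$. For $u\in\Lambda$, define
\[
M(u):W_T\to W_T,\qquad\omega\mapsto\pr(u\omega).
\]
If $u$ is regular at $x$, then
\begin{equation}\label{residue}
\res_x\circ M(u)=u(x)\res_x.
\end{equation}
For $x\in T\setminus\{\infty\}$ and $b\geq0$, composing the maps \eqref{step} gives bijections
\begin{equation}\label{bij}
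M(z_x^b):V\to V,\qquad M(z_x^{-1}):V\to W_{\{x\}},\qquad M(z_x):W_{\{x\}}\to V.
\end{equation}

A \emph{word} is a finite sequence $w=(u_m,\dots,u_1)$ in $\Lambda$. It acts on $W_T$ as $M(u_m)\cdots M(u_1)$. Write $\rho(w)$ for the stable rank of this operator.

\begin{lemma}\label{realize}
Let $f$ be sufficiently divisible, $Q=p^f$, and $u=\prod_ju_j^{Q^{j-1}}$. Then $C^{fm}\circ u=w\circ C^{fm}$ on $W_T$, and
\[
\gamma\bigl(\chi_L\,\kappa(u\otimes\tfrac1{Q^m-1})\bigr)=\rho(w).
\]
\end{lemma}

\begin{proof}
For such $f$, we have $C^f\circ u_j=C^f\circ M(u_j)$ on $W_T$. Moreover, $W_T$ has a basis fixed by $C^f$ in which all $M(u_j)$ have entries in $\F_Q$. So $C^f$ commutes with them. Now use $C^{fm}\circ u=(C^fu_m)\cdots(C^fu_1)$. By \eqref{poles}, all fixed forms of $C^{fm}\circ u$ lie in $W_T$.
\end{proof}

\subsection{Words in one function}

Let $s$ be one of the $s_j$, and put $\tV=W_{\{\infty,s\}}$ and $z=z_o/z_o(s)$. Let $\mathcal R$ be the free monoid on the symbols $z^b$, $b\geq0$, acting by $\omega\mapsto\pr(z^b\omega)$. It preserves $V$, $\tV$ and $\res_s$.

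\begin{lemma}\label{algebra}
For general $L$, the following hold.

{\rm(a)} The $\mathcal R$-module $V$ is irreducible.

{\rm(b)} The data $(X,z,s,L)$, with a trivialization of $L_s$, have a model over a finite field $\F_q$ with the following property. For every $\omega\in\tV$ with $\res_s\omega=1$, the additive group generated by the $w\omega-\omega$, $w\in\mathcal R$, contains $V(\F_q)$.

{\rm(c)} Consider two sets of data $(X_i,T,L_i)$ with the same $N$ and with $L_1$, $L_2$ general. If the $\mathcal R$-module $V_2$ is a Galois conjugate of $V_1$, there is an isomorphism of schemes $\alpha:X_1\to X_2$ which preserves $o$ and $\infty$ and satisfies $\alpha^*L_2\cong L_1$.
\end{lemma}

\begin{proof}
Write $z=\tilde z^{p^e}$ with $\tilde z$ separable, and $L=\tilde L^{p^e}$ with $\tilde L\in J[p']$. The operator $C^e$ is a semilinear bijection from the spaces $W_S$ for $L$ to those for $\tilde L$, and it intertwines the actions of $z^b$ and $\tilde z^b$. So we may assume that $z$ is separable. For (c), the proof will give $\alpha^*\tilde z_2=\tilde z_1$. Comparing degrees then shows that the two exponents $e$ agree.

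Put $K=\Fb(z)$. Choose a finite extension $\widetilde K/K$ which is Galois over $\F_p(z)$ and contains the function fields of the curves under consideration. Let $\widetilde X$ be its smooth projective curve. Since $g\geq2$, distinct $\mathbb P^1$-morphisms $\widetilde X\to X$ induce distinct homomorphisms on Jacobians. For general $L$, the pullbacks of $L$ under these morphisms are therefore pairwise non-isomorphic. The same then holds for all Galois conjugates of $(X,z,L)$.

Let $\mathcal D$ be the space of rational sections of $\Omega\otimes L$, viewed as a $K$-vector space with the operator $C^f$. Under the trace pairing, it is dual to the space of rational sections of $L^{-1}$ with the operator $F^f$. This Frobenius module corresponds to the representation of ${\rm Gal}(K^{\rm sep}/K)$ induced from $\chi_L^{-1}$ (\cite[Proposition 4.1.1]{K}). Over $\widetilde K$, the representation is a sum of distinct characters, which are permuted transitively. Hence $\mathcal D$ is simple. Moreover, $\mathcal D$ determines $(X,z,L)$: take the stabilizer of one of these lines, and its character on that line.

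Let $Y$ be an $\mathcal R$-stable subspace of $W_S$, where $\infty\in S$. Choose $f$ with $C^fY=Y$, and put
\[
\mathcal Y=\{\omega\in\mathcal D\mid\pr(z^b\omega)\in Y\text{ for all }b\geq0\}.
\]
This is a $C^f$-stable $\Fb[z]$-module containing $Y$. So $K\mathcal Y$ is $C^f$-stable, and equals $\mathcal D$ if $Y\neq0$. In that case $\mathcal Y$ contains $a(z)H^0(X\setminus\{\infty\},\Omega\otimes L)$ for some polynomial $a\neq0$. A high power of $C^f$ maps this space onto $H^0(X\setminus\{\infty\},\Omega\otimes L)$. We conclude:
\begin{equation}\label{socle}
\text{every nonzero $\mathcal R$-stable subspace of $W_S$ contains $V$.}
\end{equation}
This proves (a).

Apply the same construction to the graph $Y\subset V_1\oplus V_2$ of a linear isomorphism of $\mathcal R$-modules. Since $Y\not\supseteq V_1$, the submodule $K\mathcal Y$ of $\mathcal D_1\oplus\mathcal D_2$ is proper. Both its projections are nonzero, so $\mathcal D_1\cong\mathcal D_2$, and the two triples $(X_i,z,L_i)$ are isomorphic. Applied to a Galois conjugate, this gives (c).

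For (b), let $k$ be the field of moduli of $(X,z,[L])$. This triple has no nontrivial automorphism, so it descends to $k$. The bundle $L$ descends too, since $\infty$ is rational. By the previous paragraph, $V$ is isomorphic to its conjugate by $\sigma\in{\rm Gal}(\Fb/\F_p)$ only if $\sigma$ fixes $k$. Together with (a), this shows that $\F_p[\mathcal R]$ maps onto ${\rm End}_k(V(k))$.

Let $\F_q$ be the residue field of $s$ on this model. Let $S$ consist of $\infty$ and the conjugates of $s$ over $k$. The monoid $\mathcal R$ acts trivially on $W_S/V$. Hence the additive span $\mathcal I$ of the operators $w-1$ is a left ${\rm End}_k(V(k))$-submodule of ${\rm Hom}_k(W_S(k),V(k))$. Its common kernel is zero by \eqref{socle}, so it is the whole module. In particular, for $c\in\F_q$ and $v\in V(k)$, it contains
\[
\omega\longmapsto\Bigl(\sum_{\sigma\in{\rm Gal}(\F_q/k)}\sigma(c)\res_{\sigma s}\omega\Bigr)v.
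\]
This operator sends the form $\omega$ in (b) to $cv$.
\end{proof}

The order of $L$ is at most $(1+\sqrt q)^{2g}$. So we may assume that $q$ exceeds any bound fixed in advance.

Put
\[
P=M(z_s):\tV\to V,\qquad P'=M(z_s^{-1}):V\to\tV.
\]
By \eqref{residue} and \eqref{bij}, $\ker P$ is spanned by a vector $\eta$ with $\res_s\eta=1$. The image of $P'$ is the kernel of a functional $\lambda$ with $\lambda(\eta)=1$. This functional is a multiple of $\res_\infty$, so it is nonzero on $V$. Both $\eta$ and $\lambda$ are defined over $\F_q$. Taking $g$-th exterior powers gives, for $w\in{\rm GL}(\tV)$,
\begin{equation}\label{det}
\det(PwP')=\det(PP')\,\det(w)\,\lambda(w^{-1}\eta).
\end{equation}
For $m\in V$, the \emph{translation} by $m$ is the automorphism $\tau_m(\omega)=\omega+\res_s(\omega)m$ of $\tV$.

\subsection{Translations}

Consider two sets of data $(X_i,T,L_i)$, $i\in\{1,2\}$, with the same $g$ and $N$, and with $L_i$ general. Words act on both. In this subsection we assume that
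\begin{equation}\label{hyp}
\rho_1(w)\geq\rho_2(w)\quad\text{for every word }w.
\end{equation}
Write $\tV_{i,j}$, $P_j$, $P'_j$ for the objects attached to $s=s_j$.

Define monoids of words as follows. Let $\mathcal G_0$ be generated by the $z_o^b$, $b\geq0$. For $j=1,2,3$, let $\mathcal G_j$ be generated by $\mathcal G_{j-1}$ and by those words $P_jwP'_j$, $w\in\mathcal G_{j-1}$, which are invertible on $V_2$.

By \eqref{residue} and induction, every word in $\mathcal G_{j-1}$, and every $P_jwP_j'$, preserves $V_i$ and acts diagonally on $W_T/V_i$. The positions of the zero diagonal entries do not depend on $i$. So \eqref{hyp} implies:
\begin{equation}\label{transfer}
\text{if $P_jwP'_j$ is invertible on $V_2$, then it is invertible on $V_1$.}
\end{equation}

Each word in $\mathcal G_{j-1}$ acts invertibly on $\tV_{i,j}$. Rescale this action so that it preserves $\res_{s_j}$. All these operators are defined over one finite field, so they form a finite group
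\[
G_j\subset{\rm GL}(\tV_{1,j})\times{\rm GL}(\tV_{2,j}),
\]
which contains the image of $\mathcal R$. Let $\mathcal T_j\subset V_1\times V_2$ be its subgroup of translations.

\begin{proposition}\label{translations}
For $i=1,2$, the $i$-th projection of $\mathcal T_3$ contains the group $V_i(\F_q)$ given by Lemma \ref{algebra}(b) for $X_i$ and $s_3$.
\end{proposition}

\begin{proof}
By \cite[Theorem 0.2]{LP}, there is a constant $c$, depending only on $g$, with the following property. Every finite subgroup $\Delta\subset{\rm GL}_{2g}(\Fb)$ has normal subgroups $\Delta_3\subseteq\Delta_2\subseteq\Delta_1$ such that $[\Delta:\Delta_1]\leq c$, the group $\Delta_1/\Delta_2$ is a product of non-abelian simple groups, $\Delta_2/\Delta_3$ is abelian of order prime to $p$, and $\Delta_3$ is a $p$-group.

Fix a finite field $k_0$ containing all roots of unity of order $\leq c$ and all the values $z_x(s_j)$ on both curves. Rescaling changes determinants only by elements of $k_0^\times$. We may assume that $q>\#k_0$ for all six fields $\F_q$ which occur. Write $\det_i$ for the determinant on $V_i$. We make two observations.

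\smallskip
(I) \emph{If some word in $\mathcal G_{j-1}$ has $\det_i\notin k_0$, then the $i$-th projection of $\mathcal T_j$ contains $V_i(\F_q)$.}

Take $\Delta=G_j/\mathcal T_j\subset{\rm GL}(V_1\oplus V_2)$. Since $V_1$ and $V_2$ are irreducible, $\Delta_3=1$. If $\Delta_2$ acted trivially on $V_i$, then $\det_i$ would factor through $\Delta/\Delta_1$ and take values in $k_0$. So $V_i^{\Delta_2}=0$. By the Schur-Zassenhaus theorem, $\Delta_2$ lifts to a subgroup $\Delta'\subset G_j$, and $G_j=\mathcal T_j\cdot N_{G_j}(\Delta')$. The group $\Delta'$ fixes a unique $\omega\in\tV_{i,j}$ of residue $1$, so its normalizer fixes $\omega$ too. Therefore $w\omega-\omega$ lies in the $i$-th projection of $\mathcal T_j$ for every $w\in G_j$. Now apply Lemma \ref{algebra}(b).

\smallskip
(II) \emph{If some $w\in G_j$ satisfies $\lambda_2(w\eta_2)\neq0$ and $\lambda_i(w\eta_i)\notin k_0$, then some word in $\mathcal G_j$ has $\det_i\notin k_0$.}

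Represent $w^{-1}$ by a word. By \eqref{det}, the word $P_jw^{-1}P'_j$ belongs to $\mathcal G_j$, and one of $P_jP'_j$, $w^{-1}$, $P_jw^{-1}P'_j$ has $\det_i\notin k_0$.

\smallskip
By Lemma \ref{algebra}(b), for each $i$ and $j$ the values $\lambda_i(w\eta_i)$, $w\in G_j$, generate an additive group containing $\F_q$. So one of them lies outside $k_0$. For $(i,j)=(2,1)$, observation (II) now gives a word in $\mathcal G_1$ with $\det_2\notin k_0$. By (I), the second projections of $\mathcal T_2$ and $\mathcal T_3$ contain the respective groups $V_2(\F_q)$.

Next take $j=2$, and choose $w\in G_2$ with $\lambda_1(w\eta_1)\notin k_0$. For $m=(m_1,m_2)\in\mathcal T_2$ we have
\[
\lambda_i(\tau_mw\eta_i)=\lambda_i(w\eta_i)+\lambda_i(m_i).
\]
For $i=1$, this lies in $k_0$ for at most half of the elements $m$. For $i=2$, it vanishes for at most a third of them, since $q\geq3$. So (II) applies to some $\tau_mw$, and gives a word in $\mathcal G_2$ with $\det_1\notin k_0$. Apply (I) once more.
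\end{proof}

\begin{proposition}\label{compare}
Under \eqref{hyp}, there is an isomorphism of schemes $\alpha:X_1\to X_2$ which preserves $o$ and $\infty$ and satisfies $\alpha^*L_2\cong L_1$.
\end{proposition}

\begin{proof}
Take $s=s_3$ and $\mathcal T=\mathcal T_3$. By \eqref{det} and \eqref{transfer}, every $m\in\mathcal T$ satisfies
\[
\lambda_1(m_1)=-1\ \Longrightarrow\ \lambda_2(m_2)=-1.
\]
By Proposition \ref{translations}, some $m$ has $\lambda_1(m_1)=-1$. Adding elements of $\mathcal T\cap(0\times V_2)$ to this $m$, we see that $\lambda_2$ vanishes on $\mathcal T\cap(0\times V_2)$. This group is $\mathcal R$-stable and $V_2$ is irreducible, so it is zero.

Thus the second projection of $\mathcal T$ is a nonzero quotient of the first, as an $\F_p[\mathcal R]$-module. After extension of scalars to $\Fb$, the composition factors of the $i$-th projection are Galois conjugates of $V_i$. So Lemma \ref{algebra}(c) applies.
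\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{vanishing}
For general $L\in J[p']$, there is a nonempty open subset of the torus $\Lambda\otimes\mathbb R/\Z$ such that $\gamma(\chi_L\kappa(\beta))=0$ for every $\beta\in\Lambda\otimes\Z_{(p)}/\Z$ in this subset.
\end{theorem}

\begin{proof}
Apply Proposition \ref{translations} to two copies of $(X,T,L)$, and take $s=s_3$. Rescale $P$ and $P'$ so that they are defined over $\F_q$. Let $\mathcal S$ be the monoid of endomorphisms of $V(\F_q)$ generated by $\mathcal R$ and the $P\tau_mP'$, $m\in V(\F_q)$. Each element of $\mathcal S$ is a nonzero scalar multiple of the action of a word.

Let $v\in V(\F_q)$ be nonzero. The functional $\res_s\circ P'$ is nonzero and $V$ is irreducible, so $c=\res_s(P'wv)\neq0$ for some $w\in\mathcal R$. Put $m=\eta-c^{-1}P'wv\in V(\F_q)$. Then
\[
P\tau_mP'wv=cP\eta=0.
\]
So every vector is killed by some element of $\mathcal S$, and an element of minimal rank must be zero. The operator $M(\prod_xz_x)$ maps $W_T$ into $V$. Hence some word acts as zero on $W_T$.

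We now write $\Lambda$ additively and give it the supremum norm on divisors. Lemma \ref{realize} provides $u_0\in\Lambda$ and $Q_0=p^{f_0}$ with $C^{f_0}(u_0W_T)=0$ and $\|u_0\|\leq Q_0/4$. Let $\beta\in\Lambda\otimes\Z_{(p)}$ satisfy $\|Q_0\beta-u_0\|<1/2$. Write $\beta=u/(Q-1)$, where $Q=Q_0Q'$ and $Q'=p^{f'}$ is a large power of $Q_0$.

As $\|\beta\|<1$, every solution $\omega$ of \eqref{fixed} lies in $W_T$. The element $u'=u-Q'u_0=Q'(Q_0\beta-u_0)-\beta$ has norm at most $Q'-1$. So $C^{f'}(u'\omega)\in W_T$, and
\[
\omega=C^{f_0}\bigl(u_0\,C^{f'}(u'\omega)\bigr)=0.\qedhere
\]
\end{proof}

\section{Surjections onto fundamental groups of singular curves}\label{s3}

\begin{theorem}\label{nodeg}
Let $X_1^\bp$, $X_2^\bp$ be pointed stable curves over $\Fb$ of the same type $(g,n)$, with $n\geq1$, and let $\phi:\Pi_1\to\Pi_2$ be a surjection. If $X_1$ is smooth, then $X_2$ is smooth.
\end{theorem}

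\begin{proof}
Suppose that $X_2$ is singular. Passing to corresponding coverings, we may assume that it satisfies Condition S. Then it has at least two components.

\emph{Step 1. Choice of five points.} Let $\nu\geq5$ be a prime different from $p$ and larger than the number of nodes. No node is separating, so there is a homomorphism $\Pi_2\to\Z/\nu$ which is unramified at the marked points and ramified at every node. Pass to the corresponding coverings. Let $T$ consist of five points in the fibre over one marked point. They lie on a single component of the new curve $X_2$. Let $X_w$ be another component.

Fix $\ell\neq\nu$. For $\beta\in\Lambda\otimes\Q_\ell/\Z_\ell$, let $\psi_\beta$ be the character of $\Pi_2$ with $\phi^*\psi_\beta=\kappa(\beta)$. The norm of any $u\in\Lambda$ under $\Z/\nu$ is constant. So the product of the $\nu$ conjugates of $\psi_\beta$ is trivial. These conjugates agree on the inertia group of each node, because the covering is totally ramified there. Hence $\psi_\beta$ is unramified at all nodes. It is also unramified at the marked points outside $T$. Thus it restricts to a character of the projective curve $X_w$.

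\emph{Step 2. Choice of an unramified character.} Let $\mathcal E$ be the divisible group of characters of $\pi_1^{\text{\'et}}(X_2)$ of $\ell$-power order. It surjects onto $J_w[\ell^\infty]$, where $J_w$ is the Jacobian of $X_w$.

We claim that $\phi^*\mathcal E\subset J_1[\ell^\infty]$ is Zariski dense. Consider the cup product on the first $\Q_\ell$-cohomology of the pro-$\ell$ surface group obtained by filling in the marked points. The orthogonal complement of $H^1_{\text{\'et}}(X_2,\Q_\ell)$ is $H^1(\Gamma_{X_2^\bp},\Q_\ell)$, which is contained in it. So if $A\subseteq J_1$ is the closure of $\phi^*\mathcal E$, then $V_\ell A$ contains its own orthogonal complement for the Weil pairing. That pairing is nondegenerate on $V_\ell A$, so $A=J_1$.

By Theorem \ref{theta} and Lemma \ref{boxall}, there is a thin set $Z_w\subset J_w[\ell^\infty]$, which we may take to be a finite union of cosets, outside which $h(\xi^{-1})=g_w-1>0$. By Lemma \ref{boxall} and the claim, the $\chi\in\mathcal E$ for which $\phi^*\chi$ is not general form a thin set. So we can choose $\chi\in\mathcal E$ such that $\chi|_{X_w}\notin Z_w$ and Theorem \ref{vanishing} applies to $\phi^*\chi$.

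\emph{Step 3. The contradiction.} The $\beta$ with $(\chi\psi_\beta)|_{X_w}\in Z_w$ form a finite union of cosets not containing $0$. This set is thin. By Theorem \ref{vanishing} and \eqref{notthin}, some $\beta$ outside it has $\gamma(\phi^*\chi\cdot\kappa(\beta))=0$. Put $\xi=(\chi\psi_\beta)^{-1}$. Then \eqref{gamma} gives $h(\xi)\leq h(\phi^*\xi)=0$.

On the other hand, $H^1(-,\F_p)$ of the cyclic covering defined by $\xi$ surjects onto $H^1(-,\F_p)$ of its normalization. Taking eigenspaces, we get $h(\xi)\geq h(\xi|_{X_w})=g_w-1>0$.
\end{proof}

\section{Reconstruction of units and of smooth curves from surjections}\label{s4}

\subsection{Units}

The first lemma combines a dimension count in the style of Popa-Roth \cite{PR} with the density of Frobenius-periodic bundles (cf.\ \cite{DM}).

\begin{lemma}\label{bundle}
Let $X$ be a smooth projective curve of genus $g\geq2$ over $\Fb$. Let $A\subseteq J$ be a nonzero abelian subvariety, and $\mathfrak B$ a finite set of semistable bundles of slope $g-1$. There is a representation of $\pi_1(X)$ whose bundle $E$ has the following property. For all $i\geq0$, $\mathcal B\in\mathfrak B$ and $t\in J$, there is $L\in A$ with
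\[
H^0(\mathcal B\otimes F^{i*}E\otimes t\otimes L)=0.
\]
\end{lemma}

\begin{proof}
Let $\mathcal F_0,\dots,\mathcal F_g$ be pairwise non-isomorphic stable bundles of slope $1-g$. We claim that, for large $r$, the stable bundles $E$ of rank $r$ and degree $0$ which receive a nonzero map from every $\mathcal F_j$ have codimension $>g$ in moduli.

Let $\mathcal H\subseteq E$ be the sum of the images of such maps. It is a quotient of $\bigoplus\mathcal F_j$ of degree $\leq0$, so it varies in a family whose dimension is bounded independently of $r$. For fixed $\mathcal H$, regard $E$ as an extension of a coherent sheaf by $\mathcal H$. The stack of pairs $(E,\mathcal H\hookrightarrow E)$ then has dimension $-\chi(E/\mathcal H,E)$, while the stack of all $E$ has dimension $-\chi(E,E)$. So the $E$ which contain $\mathcal H$ have codimension at least
\[
-\chi(\mathcal H,E)+\dim{\rm Aut}\,\mathcal H
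=r\bigl(\deg\mathcal H+(g-1)\,{\rm rk}\,\mathcal H\bigr)+\dim{\rm Aut}\,\mathcal H.
\]
If $\mathcal H$ has slope $>1-g$, this is at least $r$. Otherwise $\mathcal H=\bigoplus\mathcal F_j$, and it equals $g+1$. The claim follows.

Suppose that $H^0(\mathcal B\otimes E\otimes L)\neq0$ for all $L\in A$. Since $A$ is irreducible, the same holds with $\mathcal B$ replaced by one of its stable factors $\mathcal B'$. Apply the claim to $g+1$ non-isomorphic bundles $(\mathcal B'\otimes L_j)^\vee$, $L_j\in A$. We find that such $E$ have codimension $>g$, so their twists by $J$ are not dense. Hence the required property for $i=0$ holds on a dense open subset $\mathcal U$ of the moduli space of stable bundles of rank $r$ with trivial determinant.

Let $X$ and $\mathcal U$ be defined over $\F_{p^e}$. Frobenius pullback is a dominant rational map \cite[Theorem A.6]{O}. So the $E$ with $F^{i*}E\in\mathcal U$ for $0\leq i\leq e$ contain a dense open set defined over $\F_{p^e}$. By Hrushovski's theorem \cite[Theorem 0.1]{Va}, the graph of a dominant rational self-map meets the graphs of all large powers of Frobenius. So for some such $E$, the bundle $F^{e*}E$ is a Galois conjugate of $E$. This $E$ is periodic, and all its Frobenius pullbacks lie in $\mathcal U$.
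\end{proof}

The next lemma uses an argument of Anderson-Indik \cite{AI}.

\begin{lemma}\label{point}
Let $X$ be a non-ordinary smooth projective curve of genus $g$ over $\Fb$, and $\mathcal F$ a nonzero bundle of slope $g-1$. Then $H^0(\mathcal F\otimes t)\neq0$ for some $t\in J[p']$.
\end{lemma}

\begin{proof}
Let $A\subseteq J$ be a simple non-ordinary abelian subvariety. The set $\Theta=\{t\in A\mid H^0(\mathcal F\otimes t)\neq0\}$ is the zero set of a section of an ample line bundle (cf.\ \cite{R1}). If $\dim A=1$, then $A$ is supersingular, and any point of $\Theta$ will do.

Otherwise $\Theta$ contains the image of a nonconstant map $\iota:Y\to A$ from a smooth projective curve. Fix $y_0\in Y$. The map $\iota_*:J_Y\to A$ is surjective, so there is $\tau\in J_Y[p^\infty]$ such that $\iota(y_0)+\iota_*\tau$ has order prime to $p$. Let $Y$, $y_0$ and $\tau$ be defined over $\F_q$, and let $a$ be a large prime. Then $J_Y(\F_{q^a})$ and $J_Y(\F_q)$ have the same $p$-primary part. Chebotarev's theorem for the Lang covering of $Y$ gives $y\in Y(\F_{q^a})$ such that $[y-y_0]$ has trace $a\tau$ in $J_Y(\F_q)$. The $p$-primary part of $[y-y_0]$ is then $\tau$. Take $t=\iota(y)$.
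\end{proof}

\begin{proposition}\label{units}
Let $X_1^\bp$, $X_2^\bp$ be smooth over $\Fb$ of the same type, with $g\geq2$ and $X_1$ non-ordinary. Let $\phi:\Pi_1\to\Pi_2$ be a normalized surjection. Let $x\neq y$ be marked points, and let $z_i$ be a function on $X_i$ with divisor $N(x-y)$, $N>0$. Then
\[
\phi^*\kappa(z_2\otimes\beta)=\kappa(z_1\otimes\beta)\qquad\text{for all }\beta\in\Z_{(p)}/\Z.
\]
\end{proposition}

\begin{proof}
The two characters agree on inertia groups. So there is a homomorphism $\delta:\Z_{(p)}/\Z\to J_2[p']$ with
\[
\kappa(z_1\otimes\beta)=\phi^*\bigl(\kappa(z_2\otimes\beta)\,\chi_{\delta(\beta)}\bigr).
\]
Suppose that $\delta$ is nonzero on $\Q_\ell/\Z_\ell$. The closure $A$ of $\delta(\Q_\ell/\Z_\ell)$ is a nonzero abelian subvariety. Apply Lemma \ref{bundle} on $X_2$ to $A$ and the bundles $\mathcal B_a$ of Section \ref{cartier}. We obtain a representation $\VV$, with bundle $E_2$. Let $E_1$ be the bundle of $\phi^*\VV$. Lemma \ref{point} gives $t_1\in J_1[p']$ with $H^0(\mathcal B_0\otimes E_1\otimes t_1)\neq0$. The property in Lemma \ref{bundle} is unaffected by twisting $\VV$ by an unramified character. So we may assume that
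\[
H^0(X_1,\mathcal B_0\otimes E_1)\neq0.
\]

There are only finitely many bundles $\mathcal B_a\otimes F^{i*}E_2$. Hence, for general $L\in A[p']$, all the maps \eqref{step} with $E=F^{i*}(E_2\otimes L)$ are bijective. Proper subgroups of $\Q_\ell/\Z_\ell$ are finite. So by Lemma \ref{boxall}, $\delta(\beta)$ is general for all but finitely many $\beta\in\Q_\ell/\Z_\ell$. Choose such a $\beta$ with $0<\beta<1/(pN)$, and write $\beta=b/(Q-1)$ with $Q=p^f$ and $f$ sufficiently divisible.

By \eqref{poles}, on either curve the solutions of \eqref{fixed} with $u=z_i^b$ lie in $H^0(\Omega(y)\otimes E)$. On this space, $C^f\circ z_i^b$ is multiplication by $z_i^b$ followed by $f$ maps of the form \eqref{step}. The last of them has $a=0$, because $bN<Q/p$. For $E=E_2\otimes\delta(\beta)$ all these maps are bijective. For $E=E_1$ the last one is not. Therefore
\[
\gamma\bigl(\phi^*\VV\otimes\kappa(z_1\otimes\beta)\bigr)<g\dim\VV
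=\gamma\bigl(\VV\otimes\chi_{\delta(\beta)}\kappa(z_2\otimes\beta)\bigr),
\]
which contradicts \eqref{mono}.
\end{proof}

\subsection{Smooth curves}

\begin{theorem}\label{smooth}
Let $X_1^\bp$, $X_2^\bp$ be smooth over $\Fb$ of the same type $(g,n)$, with $n\geq1$, and let $\phi:\Pi_1\to\Pi_2$ be a normalized surjection. There is an $\Fb$-isomorphism $X_1\to X_2$ which induces the same bijection of marked points as $\phi$.
\end{theorem}

\begin{proof}
Every smooth projective curve of genus $\geq2$ has a non-ordinary \'etale Galois covering of degree prime to $p$ \cite{R2}. So, after passing to corresponding Galois coverings, we may assume that $g\geq2$, $n\geq5$, and $X_1$ is non-ordinary. We must then find an isomorphism which commutes with the covering group.

Define $\Phi:J_2[p']\to J_1[p']$ by $\chi_{\Phi L}=\phi^*\chi_L$. Choose five marked points $T$. Let $\mathfrak I$ be the profinite set of isomorphisms of schemes $X_1\to X_2$ which preserve $o$ and $\infty$.

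\emph{Step 1. For each $L\in J_2[p']$, some $\alpha\in\mathfrak I$ satisfies $\alpha^*L=\Phi L$.} Take $\ell$ prime to the order of $L$. By Lemma \ref{boxall}, there is $L'\in J_2[\ell^\infty]$ such that both $L_2=L\otimes L'$ and $L_1=\Phi L_2$ are general. Lemma \ref{realize}, Proposition \ref{units} and \eqref{mono} show that \eqref{hyp} holds. Proposition \ref{compare} gives $\alpha$ with $\alpha^*L_2=\Phi L_2$. Now take prime-to-$\ell$ parts.

\emph{Step 2. Some $\alpha\in\mathfrak I$ satisfies $\alpha^*=\Phi$.} For each $\ell$, let $\Sigma_\ell\subseteq T_\ell J_2$ be the union of the kernels of those maps $\alpha^*-\Phi$ which are nonzero on $T_\ell J_2$. We show that $\Sigma_\ell$ has measure zero.

The maps $\alpha^*$ on $T_\ell J_2$ form finitely many families $\alpha_j^*\pi^a$, $a\in\Z_\ell$. Here $\pi\equiv1\pmod{\ell^2}$ is the Frobenius of a model of $X_2$. No eigenvalue of $\pi$ is a root of unity, so two members of one family differ by a map of rank $2g>2$. Hence only finitely many of the maps $\alpha^*-\Phi$ have rank $\leq1$. The kernels of the others have codimension $\geq2$ and depend analytically on one parameter, so their union has measure zero.

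Choose $v_\ell\in T_\ell J_2\setminus\Sigma_\ell$ for every $\ell$. By Step 1 and the compactness of $\mathfrak I$, there is $\alpha$ with $\alpha^*v_\ell=\Phi v_\ell$ for all $\ell$ at once. Then $\alpha^*=\Phi$.

\emph{Step 3. Conclusion.} Since $\phi$ is the identity on the inertia groups $\widehat\Z(1)^{p'}$, it is compatible with the trace maps on $H^2$ of the projective curves. So $\Phi$ preserves the Weil pairing. Hence $\alpha$ fixes all roots of unity, that is, $\alpha$ is an $\Fb$-isomorphism. As $g\geq2$, it is the only $\Fb$-isomorphism which induces $\Phi$. In particular it does not depend on $T$. Any marked point can serve as $o$, so $\alpha$ preserves all marked points. Finally, $\Phi$ commutes with the covering group, so by uniqueness $\alpha$ does too.
\end{proof}

\section{Reconstruction of nodes from surjections}\label{s5}

In this section $X_1^\bp$ and $X_2^\bp$ are pointed stable curves of the same type over arbitrary algebraically closed fields of characteristic $p$, and $\phi:\Pi_1\to\Pi_2$ is a surjection. Statements like Proposition \ref{cut} below were conjectured in \cite{Y3}, and proved there in genus $0$ under additional assumptions.

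Fix an odd prime $\ell$ dividing $p^2+1$. Then $-1$ is a power of $p$ modulo every power of $\ell$.

\begin{lemma}\label{valence}
Suppose that both curves satisfy Condition S, and that $X_1$ has $c$ components. Then each component of $X_1$ contains at most $4(c+r_{X_2})$ nodes.
\end{lemma}

\begin{proof}
Specializing $X_2^\bp$ without changing its dual graph, we may assume that it is defined over $\Fb$. Let $\mathcal E$ be the group of characters of $\pi_1^{\text{\'et}}(X_2)$ of $\ell$-power order. By Theorem \ref{theta} and Lemma \ref{boxall}, applied to each component, every $\chi\in\mathcal E$ outside a thin set is nontrivial and satisfies
\[
h(\chi)=\sum_w(g_w-1)+\#\{\text{nodes of }X_2\}=g-1.
\]

For such $\chi$, let $Y\to X_1$ be the cyclic covering defined by $\phi^*\chi$. It is unramified at the marked points, so each nontrivial eigenspace of $H^1(Y,\mathcal O_Y)$ has dimension $g-1$. Since $h(\phi^*\chi)\geq g-1$, Frobenius is bijective on the sum of the eigenspaces attached to the $\chi^{p^i}$. It is then bijective on the quotient of this sum which belongs to the normalization of $Y$ over one component $X_v$.

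Let $X_v$ contain $m$ nodes, and let $a_1,\dots,a_m\in\Q_\ell/\Z_\ell$ be the local exponents of $\phi^*\chi$ at them. Write $\langle a\rangle\in[0,1)$ for the representative of $a$. If some $a_e\neq0$, the eigenspaces over $X_v$ attached to $\chi^{\pm1}$ have dimensions $g_v-1+\sum_e\langle\pm a_e\rangle$. They are equal, because $\chi^{-1}$ is one of the $\chi^{p^i}$. So in all cases
\begin{equation}\label{half}
\sum_e\langle a_e\rangle\leq m/2.
\end{equation}

The characters unramified at the marked points realize all cycles of the dual graph of $X_1$ as systems of exponents. So their exponents at $X_v$ form a group of corank $\geq m-c$. The group $\mathcal E$ is divisible of corank $2g-r_{X_2}$. Hence its image in $(\Q_\ell/\Z_\ell)^m$ has corank $d\geq m-c-r_{X_2}$, and it surjects onto some $d$ of the coordinates. By \eqref{notthin}, we can choose $\chi$ with these coordinates in $(2/3,1)$. Then \eqref{half} gives $d\leq3m/4$, and the lemma follows.
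\end{proof}

The map $\phi$ identifies the first $\Q_\ell$-homology groups of $\Pi_1$ and $\Pi_2$, taken modulo the inertia groups of marked points. Under Condition S, the inertia group of each node spans a line in this space, which we call a \emph{node line}. Under a covering, node lines map onto node lines.

\begin{lemma}\label{lines}
If both curves satisfy Condition S, every node line of $X_1$ is a node line of $X_2$.
\end{lemma}

\begin{proof}
Suppose that the line of a node $e$ of $X_1$ is not. Then there is a surjection $\Pi_2\to\Z_\ell$, unramified at the marked points, which vanishes on the line of $e$, on no node line of $X_2$, and on the homology of no component of $X_1$. In the resulting tower of corresponding coverings, the number of components over $X_1$ and the number of nodes over $X_2$ are bounded. The number of nodes over $e$ is unbounded. This contradicts Lemma \ref{valence}.
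\end{proof}

\begin{proposition}\label{cut}
There is a set $\mathcal N$ of nodes of $X_2$ with the following properties. The semi-graph $\Gamma_{X_1^\bp}$ is isomorphic to the one obtained from $\Gamma_{X_2^\bp}$ by contracting the closed edges outside $\mathcal N$. For a vertex $v$ of $\Gamma_{X_1^\bp}$, let $X_{2,v}^\bp$ be the corresponding piece of $X_2^\bp$ cut at $\mathcal N$. Then $X_{2,v}^\bp$ has the same type as $\widetilde X_{1,v}^\bp$, and $\phi$ restricts to a surjection
\[
\phi_v:\adm(\widetilde X_{1,v}^\bp)\longrightarrow\adm(X_{2,v}^\bp),
\]
which matches inertia groups according to the isomorphism of semi-graphs.
\end{proposition}

\begin{proof}
Fix an open normal subgroup $H_0\subseteq\Pi_2$ whose corresponding coverings satisfy Condition S. Below, $H$ denotes an open subgroup of $H_0$, and $X_{i,H}$ denotes the covering of $X_i$.

Let $\mathcal N$ consist of the nodes $e$ of $X_2$ such that, for every $H$, all nodes of $X_{2,H}$ over $e$ give node lines of $X_{1,H}$. Suppose that $e\notin\mathcal N$. Then, for all sufficiently small $H$ normal in $\Pi_2$, no node over $e$ gives a node line of $X_{1,H}$. This follows by pushing lines forward and using the action of $\Pi_2/H$. By Lemma \ref{lines}, for such $H$ the node lines of $X_{1,H}$ are exactly the lines of the nodes over $\mathcal N$. Pushing forward, we get the same statement for every $H$.

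Smooth the nodes of $X_{2,H}$ which do not lie over $\mathcal N$. This does not change the maximal pro-$\ell$ quotient of $H$. Call the new dual semi-graph $\Gamma'_H$. We use Mochizuki's criterion \cite[Theorem 1.6(ii)]{M}. It says that an isomorphism of pro-$\ell$ admissible fundamental groups comes from an isomorphism of the associated semi-graphs of groups, provided that on the abelianization of every open subgroup it preserves the submodules generated by the edge groups and by the vertex groups.

In our case the edge submodules are saturated, and they correspond by Theorem \ref{yang} and the previous paragraph. Modulo the inertia groups of marked points, the vertex submodules are their orthogonal complements \cite[Proposition 1.3]{M}. So we obtain isomorphisms $\Gamma_{X_{1,H}^\bp}\cong\Gamma'_H$, which match the pro-$\ell$ vertex and edge groups.

A vertex or an edge is determined by any open subgroup of its group \cite[Proposition 1.2]{M}. So these isomorphisms are compatible with inclusions and conjugation of the subgroups $H$. In the limit we get a $\Pi_2$-equivariant isomorphism of profinite semi-graphs. Its quotient by $\Pi_2$ is the asserted isomorphism. Comparing stabilizers gives $\phi_v$ and the statement on inertia groups.

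Finally, $\widetilde X_{1,v}^\bp$ and $X_{2,v}^\bp$ have equally many marked points. Over $H_0$ they have coverings of equal degree with isomorphic pro-$\ell$ groups. So their Euler characteristics agree, and hence so do their types.
\end{proof}

\section{The Homeomorphism Conjecture for closed points in arbitrary genus}\label{s6}

Fix a dual semi-graph of type $(g,n)$, with vertices $v$ of types $(g_v,n_v)$. For each $v$, let $Z_v$ be either the whole space $\overline M_{g_v,n_v}$, or a closed point of $M_{g_v,n_v}$. In the second case we require $n_v\geq1$. Let $Z\subseteq\overline M_{g,n}$ be the image of $\prod_vZ_v$ under the clutching morphism. Let $Z'$ be the union of the finitely many translates of $Z$ under ${\rm Gal}(\Fb/\F_p)\times S_n$.

\begin{theorem}\label{final}
Let $q$ be the generic point of $Z$, and let $q'\in\overline M_{g,n}$. There is an open continuous homomorphism $\phi:\adm(q)\to\adm(q')$ if and only if $q'\in Z'$. The image of $Z$ in $\overline\Pi_{g,n}$ is closed.
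\end{theorem}

\begin{proof}
If $q'\in Z'$, a specialization homomorphism provides $\phi$. Conversely, suppose that $\phi$ exists. It is surjective. Since $Z'$ is closed, it suffices to show that every closed specialization of $q'$ lies in $Z'$. Composing $\phi$ with a specialization homomorphism, we may therefore assume that $q'$ is closed.

Let $X_1^\bp$, $X_2^\bp$ be the curves of $q$, $q'$. Proposition \ref{cut} gives pieces $X_{2,v}^\bp$ and surjections $\phi_v$. If no $Z_v$ is a closed point, this already shows that $q'\in Z'$. Otherwise every piece has a marked point, and Theorem \ref{yang} attaches an automorphism $\sigma_v$ of $\Fb$ to each $\phi_v$.

The two branches of a node give two identifications of its inertia group with $\widehat\Z(1)^{p'}$. On both curves, these differ by inversion. Hence $\sigma_v=\sigma_w$ for adjacent vertices, and so for all vertices. Replacing $X_2^\bp$ by a single Galois twist, we may assume that all $\phi_v$ are normalized.

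Suppose that $Z_v$ is a closed point. Then $X_{2,v}$ is smooth by Theorem \ref{nodeg}. By Theorem \ref{smooth}, $X_{2,v}^\bp$ has moduli point $Z_v$, with its marked points labelled through the isomorphism of semi-graphs. The other vertices impose no condition. Thus $q'\in Z'$.

All the groups involved are topologically finitely generated. So $[\adm(q')]$ lies in the closure of $[\adm(q)]$ if and only if $\adm(q)$ surjects onto $\adm(q')$. That closure is therefore the image of $Z'$, which equals the image of $Z$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainA} and \ref{mainB}]
The curve of $q$ has a marked point or a node, so $n_v\geq1$ at every vertex. Apply Theorem \ref{final} with all $Z_v$ closed points, so that $Z=\{q\}$. This gives everything except the last assertion of Theorem \ref{mainB}. For that, note that if $q'$ is in the orbit of $q$, the two groups are isomorphic. A surjection between isomorphic finitely generated profinite groups is an isomorphism.
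\end{proof}

\end{document}
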